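# A Berezinskii–Kosterlitz–Thouless phase for the Bose–Hubbard and quantum XY models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Bose–Hubbard model has a Berezinskii–Kosterlitz–Thouless (BKT) phase. For any hopping, repulsion and temperature, at sufficiently large filling, the one-particle density matrix is bounded below by a power of the distance with arbitrarily small exponent. We prove the same bound at low temperature for the quantum XY model of sufficiently large spin. For the Bose–Hubbard model we also obtain Bose–Einstein condensation in the thermodynamic limit, in the two-dimensional ground state and at positive temperature in higher dimensions.

## 1. Results

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge20$. The Bose–Hubbard Hamiltonian is
$$H=-t\sum_{\langle xy\rangle}(a_x^*a_y+a_y^*a_x)+\frac U2\sum_xn_x(n_x-1)-\mu\sum_xn_x,\qquad t,U>0 .$$
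Put $\rho=\mu/U+1/2$. Let $\gamma(x,y)=\langle a_x^*a_y\rangle$ in the grand-canonical Gibbs state at temperature $T=1/\beta$. By $T=0$ we mean the limit $\beta\to\infty$ at fixed $L$.

**Theorem 1.** For every $d\geq1$ and $\eta\in(0,1)$ there is $\Gamma<\infty$ with the following property. If
$$\rho\ge\Gamma\max\{U/t,\ t/U,\ T/t\},$$
then for every $L$ we have $|\langle n_x\rangle-\rho|\le\eta\rho$, and the following hold.

(a) If $d=2$ and $T>0$, or if $d=1$ and $T=0$, then
$$\gamma(x,y)\ge(1-\eta)\rho\,|x-y|^{-\eta}\qquad\text{for }1\le|x-y|\le L/20 .$$

(b) If $d=2$ and $T=0$, or if $d\ge3$ and $T\ge0$, then $\gamma(x,y)\ge(1-\eta)\rho$ for all $x,y$.

**Theorem 2.** Let $d=2$, let $L$ be even, and let $H=-2t\sum_{\langle xy\rangle}(S^1_xS^1_y+S^2_xS^2_y)$ be the spin-$S$ quantum XY model. For every $\eta\in(0,1)$ there is $\Gamma<\infty$ such that, if $S\ge\Gamma$ and $T\le tS^2/\Gamma$, then
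$$\langle S^1_xS^1_y+S^2_xS^2_y\rangle\ge(1-\eta)S^2|x-y|^{-\eta}\qquad\text{for }1\le|x-y|\le L/20 .$$

The bounds are uniform in $L$, so they pass to the thermodynamic limit. They imply phase transitions in two dimensions.

- For $\mu<-4t$, the Bose–Hubbard $\gamma$ is dominated by that of the ideal gas [Gi] and decays exponentially. There is no condensation at any $T>0$ [SPW]. So for *every* $t,U,T>0$, increasing $\mu$ leads from exponential decay to quasi-long-range order.
- XY correlations decay exponentially at high temperature, and at least as fast as a power at every $T>0$ [KT, BFU]. Theorem 2 therefore gives a phase with two-sided power-law bounds.

### Previous results

For classical spins the BKT phase was established by Fröhlich and Spencer [FS]. Proofs based on Lammers' delocalisation theorem [La] were given in [EL, AHPS]. Disordered models and non-convex interactions are treated in [DG, DEG].

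For the quantum models above, the BKT phase is a long-standing prediction (see [FWGF], and [HK] for numerics). To my knowledge, the rigorous results on the decay of correlations at $T>0$ in $d=2$ were all upper bounds [MW, KT, BFU, SPW]. The same is true of the continuum Bose gas [SU]. Exponential decay at all positive temperatures had not been excluded for any filling or any spin. Unlike quantum rotors, these models have no known representation as classical ferromagnets satisfying Ginibre's inequality.

For lattice bosons with on-site repulsion, condensation was known in the hard-core case at half filling, by reflection positivity [DLS, KLS, ALSSY]. That method does not apply to the Bose–Hubbard model. A proof of condensation for the dilute hard-sphere gas in the continuum was announced in 2026. I know it through the account in [X] and do not use it.

The main new results are Theorems 1(a) and 2. Theorem 1(b) also appears to be new. Small fillings, spin $1/2$ and the continuum gas are not covered.

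### Method

The starting point is the idea of Dario, van Engelenburg and Garban [DEG], who build on [DG, Se]. One writes an integer-valued model as a mixture of reference models in which a sparse random set of edges is *frozen*, and shows that the rough phase survives the freezing. We apply this idea to the integer current of bosonic world lines.

In [DEG] the interaction is an exact Gaussian mixture, the frozen set is compared with Bernoulli percolation, and Wells' inequality removes it. For world lines the currents obey hard constraints, and the frozen set satisfies only a Peierls bound. We therefore use a compactly supported reference weight and replace Wells' inequality by a multiscale argument.

That argument borrows spin-wave averaging from [FS], the hierarchy of isolated defects from [Ga], and the two-sided shift from [Pf] (see [MP] for shifts under hard constraints).

## 2. A stability theorem for integer flows

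A random set $B$ is **$\varepsilon$-sparse** if $\mathbb P(X\subset B)\le\varepsilon^{|X|}$ for every deterministic $X$. We use two consequences of the union bound.

- The union of two $\varepsilon$-sparse sets, however they are coupled, is $2\sqrt\varepsilon$-sparse.
- For a neighbour relation with degrees at most $k$, the set of neighbours of an $\varepsilon$-sparse set is $k\varepsilon^{1/k}$-sparse.

Let $D\ge2$. Consider the torus $\prod_{i=1}^D\mathbb Z/L_i\mathbb Z$, with vertices $\mathsf V$, positively oriented edges $\mathsf E$ and oriented plaquettes $\mathsf P$. We embed it in the flat torus and measure Euclidean distances between centres of cells. Let $\operatorname{div}$ denote outflow minus inflow. Let $\partial:\mathbb R^{\mathsf P}\to\mathbb R^{\mathsf E}$ be the boundary map, so that $\operatorname{div}\partial=0$.

A **flow model** consists of a $\sigma$-finite measure $\nu(d\xi)$, a function $b_0(\xi)\in\mathbb Z^{\mathsf V}$, and weights $w_v(\xi,m)\ge0$ that depend on $m\in\mathbb Z^{\mathsf E}$ only through the edges at $v$. For $s\in\mathbb Z^{\mathsf V}$ set
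$$Z(s)=\int\nu(d\xi)\sum_{m:\ \operatorname{div}m=b_0(\xi)+s}\ \prod_{v\in\mathsf V}w_v(\xi,m).$$
We assume $0<Z(0)<\infty$ and let $\mathbb P$ be the corresponding law of $(\xi,m)$.

A vertex $v$ is **$(R,\varepsilon)$-flat** at $(\xi,m)$ if, on $\{m':\|m'-m\|_\infty\le4R\}$, the function $\log w_v(\xi,m')$ is within $\varepsilon$ of an affine function of $(m'_e)_{e\ni v}$.

**Theorem 3.** For every $D\ge2$ and $\eta\in(0,1)$ there are $R,\varepsilon>0$ such that the following holds. Suppose that the vertices that are not $(R,\varepsilon)$-flat form an $\varepsilon$-sparse set under $\mathbb P$. Let $x,y\in\mathsf V$ satisfy $1\le r:=|x-y|\le\min_iL_i/20$, and let $s=\delta_x-\delta_y$. Then
$$\frac{\sqrt{Z(s)Z(-s)}}{Z(0)}\ge\begin{cases}(1-\eta)r^{-\eta},&D=2,\\ 1-\eta,&D\ge3.\end{cases}$$

## 3. Proof of Theorem 3

Constants $C$ depend only on $D$. We first choose a large scale $\ell_0$, then a large integer $R\ge2D$ and a small $\varepsilon$.

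### 3.1. A mixture of real flows with frozen edges

For $b\in\mathbb Z^{\mathsf V}$ let
$$\mathcal X_b=\{(J,u)\in\mathbb R^{\mathsf E}\times(\mathbb R/\mathbb Z)^{\mathsf P}:\ J\equiv\partial u \ (\mathrm{mod}\ 1),\ \operatorname{div}J=b\}.$$
We integrate over $\mathcal X_b$ by summing over $J$ and using Haar measure in $u$. If $f\in\mathbb R^{\mathsf E}$ and $h\in\mathbb R^{\mathsf P}$ satisfy $f-\partial h\in\mathbb Z^{\mathsf E}$, then translation by $(f,h)$ is a measure-preserving bijection $\mathcal X_b\to\mathcal X_{b+\operatorname{div}f}$.

The reference weight is the log-concave function
$$q(z)=\exp\Big(-\frac1{1-z^2/R^2}\Big)\mathbf 1_{|z|<R}.$$

A **representation** is a random environment $\omega$ that determines $b\in\mathbb Z^{\mathsf V}$, $\lambda\in\mathbb R^{\mathsf E}$, a set $F$ of *frozen* edges, a set $A$ of *pinned* plaquettes, and a nonnegative weight
$$W(J,u)=Q(J)\,\Psi(J|_F,u|_A),\qquad Q(J)=\prod_{e\notin F}q(J_e)e^{\lambda_eJ_e}.$$
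We require two properties.

**(R1)** $\int_{\mathcal X_b}W=1$, and $Z(s)/Z(0)\ge\mathbb E\int_{\mathcal X_{b+s}}W$ for every $s$.

**(R2)** Given $\omega$, sample $(J,u)$ from $W$ on $\mathcal X_b$. Then $(\omega,J,u)$ can be coupled with i.i.d. variables $Y_e\ge1$, with tails $\mathbb P(Y_e>z)\le Ce^{-z}$, so that $q(J_e)\ge e^{-Y_e}$ for all $e\notin F$.

The function $\Psi$ is arbitrary, and $Y$ need not be independent of $\omega$. The pins are the only remaining trace of integrality, and our aim is to remove them.

**Lemma 4.** In this coupling, if $f=0$ on $F$ and $Y_e|f_e|\le R/6$ for all $e$, then
$$\sqrt{Q(J+f)Q(J-f)}\ge Q(J)\exp\Big(-\frac{40}{R^2}\sum_eY_e^3f_e^2\Big).$$

*Proof.* The function $g=-\log q$ satisfies $g''\le10g^3/R^2$. For $e\notin F$, moving $J_e$ by at most $|f_e|$ changes $1/g$ by at most $3|f_e|/R\le1/(2Y_e)$. Hence $g\le2Y_e$ on that interval, and the second difference of $g$ is at most $80Y_e^3f_e^2/R^2$. The linear terms cancel. ∎

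**Lemma 5.** There is a representation in which $A$ consists of the plaquettes containing a frozen edge, and $A$ is $\varepsilon'$-sparse. Here $\varepsilon'\to0$ as $R\to\infty$ and $\varepsilon\to0$.

*Proof.* For $k\in\mathbb Z$, let $q_+(k)$ and $q_-(k)$ be the maximum and minimum of $q$ on $[k-2D,k+2D]$. Then $q_+$ is supported in $[-2R,2R]$, and
$$\sum_kq_+(k)\ge R/C,\qquad\sum_k\big(q_+(k)-q_-(k)\big)\le C.\tag{1}$$
Given $(\xi,m)$, we sample auxiliary variables by a rule that does not depend on $s$.

1. Sample i.i.d. integers $k_e$ with law proportional to $q_+$. Put $m^0=m-k$.

2. Call $v$ *regular* if some affine function $\varphi_v$ of the edges at $v$, with rational coefficients, satisfies
$$\varphi_v(k')\le\log w_v(\xi,m^0+k')\le\varphi_v(k')+3\varepsilon\qquad\text{for }\|k'\|_\infty\le2R.$$
Take the first such function in a fixed list, and put $\varphi_v=0$ if there is none. Flat vertices are regular. Let $\lambda$ be the linear part of $\sum_v\varphi_v$. It depends only on $(\xi,m^0)$.

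3. Sample $\tilde u\in[0,1)^{\mathsf P}$ with density proportional to $e^{\langle\lambda,\partial\tilde u\rangle}$. Put $J=k+\partial\tilde u$ and $u=\tilde u\bmod1$. Note that $|J_e-k_e|\le2D$.

4. Sample independent uniform variables $\sigma_v,\sigma_e\in[0,1]$. Call $v$ open if it is regular and $\sigma_vw_v(\xi,m)\le e^{\varphi_v(k)}$. Call $e$ open if $\sigma_eq_+(k_e)\le q(J_e)$.

Let $\omega$ record $\xi$, $m^0$, and which vertices and edges are open. Let $F$ consist of the closed edges and the edges at closed vertices. Put $b=b_0(\xi)-\operatorname{div}m^0$. The constraint in $Z(s)$ becomes $(J,u)\in\mathcal X_{b+s}$.

Fix $\omega$. An open vertex contributes $e^{\varphi_v(k)}$ and an open edge contributes $q(J_e)$. Also $e^{\langle\lambda,k\rangle}e^{\langle\lambda,\partial\tilde u\rangle}=e^{\langle\lambda,J\rangle}$. So the total weight is $Q(J)$ times a function of $(k_e,J_e)_{e\in F}$, which is a function of $(J|_F,u|_A)$. Normalising, and discarding environments of zero mass at $s=0$, gives (R1).

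Property (R2) holds with $Y_e=-\log(\sigma_eq_+(k_e))$, by (1).

Finally, a closed vertex is either non-flat or has $\sigma_v>e^{-3\varepsilon}$. A closed edge has $\sigma_eq_+(k_e)>q_-(k_e)$. The events involving $\sigma$ are independent and have probabilities at most $3\varepsilon$ and $C/R$ respectively. Hence $A$ is sparse as claimed. ∎

### 3.2. Clusters and islands

Put $\ell_{j+1}=\ell_j^{3/2}$, and let $j_*\ge0$ be minimal with $r<\ell_{j_*+1}$. Starting from Lemma 5, we construct representations $(\omega_j,F_j,A_j)$ for $j\le j_*$. Each environment includes the previous one. For $j<j_*$ we have $\ell_{j+1}\le r$, so the balls used below do not wrap around the torus.

A **$j$-cluster** is a nonempty set $\mathcal C\subset A_j$ of diameter at most $20\ell_j$, at distance more than $\ell_{j+1}$ from $A_j\setminus\mathcal C$. Distinct $j$-clusters are more than $\ell_{j+1}$ apart. Choose a centre $z_{\mathcal C}\in\mathcal C$ by a fixed rule. The **island** of $\mathcal C$ is the set of edges in $B(z_{\mathcal C},\ell_j^{5/4})$.

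We will obtain $F_{j+1}$ from $F_j$ by adding all these islands, and $A_{j+1}$ from $A_j$ by deleting some of the $j$-clusters. By induction,
$$\text{each edge of }F_j\text{ lies in an island of level}<j\text{ or in a plaquette of }A_j.\tag{2}$$

For each level $j$, choose a smooth self-map $\pi_j$ of the flat torus with these properties:

- it collapses each ball $B(z_{\mathcal C},2\ell_j^{5/4})$ to its centre;
- it is the identity outside the disjoint balls $B(z_{\mathcal C},\ell_{j+1}/3)$;
- it moves points by at most $3\ell_j^{5/4}$ and is $(1+C\ell_j^{-1/4})$-Lipschitz.

A radial map in each ball does this. Put $\Pi_j=\pi_{j-1}\circ\dots\circ\pi_0$, with $\Pi_0$ the identity. For large $\ell_0$,
$$\Pi_j\text{ is 2-Lipschitz and moves points by at most }\ell_j.\tag{3}$$
If $i<j$, then $\Pi_i$ sends the $D$-neighbourhood of an island of level $i$ into a ball collapsed by $\pi_i$. Therefore
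$$\Pi_j\text{ is constant on the }D\text{-neighbourhood of each island of level}<j.\tag{4}$$

### 3.3. Erasing clusters

Fix $\omega_j$, with weight $Q\Psi$.

**The case $D\ge3$.** Average $\Psi$ over the translations $u\mapsto u+g$, where $g$ runs over the compact group $\{g\in(\mathbb R/\mathbb Z)^{\mathsf P}:\partial g=0\}$. This changes neither the integrals in (R1) nor the law of $J$.

We claim that all $j$-clusters can now be deleted. Suppose that $(J,u)$ and $(J',u')$ satisfy $J=J'$ on $F_{j+1}$, and $u=u'$ on the pins outside the clusters. On a box of the dual lattice around a cluster $\mathcal C$, the difference $u-u'$ is a closed $\mathbb R/\mathbb Z$-valued $(D-2)$-cochain. Since $D-2\ge1$, it has a primitive on that box.

Extend the primitive by zero and take its coboundary. This gives an element $g$ of the group that equals $u-u'$ on $\mathcal C$ and vanishes on $A_j\setminus\mathcal C$. Summing over the clusters shows that the averaged $\Psi$ takes the same value at both configurations, which proves the claim.

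**The case $D=2$.** Here $\partial u$ is the gradient of $u$ on the dual lattice. Set
$$\delta=e^{-4000},\qquad n_j=\lfloor\tfrac18\log\ell_j\rfloor,\qquad\varrho_i=100\cdot4^i\ell_j\quad(1\le i\le n_j).$$
For large $\ell_0$ we have $3\varrho_{n_j}\le\ell_j^{5/4}$. Let $\psi$ equal $1$ on $[0,1]$, equal $0$ on $[2,\infty)$, and be linear in between. For each cluster define
$$\chi_{\mathcal C,i}(p)=\psi\big(|\Pi_j(p)-z_{\mathcal C}|/\varrho_i\big),\qquad p\in\mathsf P.$$
By (2)–(4), these functions have the following properties:

- $\chi_{\mathcal C,i}=1$ on $\mathcal C$ and $\chi_{\mathcal C,i}=0$ on $A_j\setminus\mathcal C$;
- $\partial\chi_{\mathcal C,i}$ vanishes on $F_j$, is bounded by $2/\varrho_i$, and is supported in $B(z_{\mathcal C},3\varrho_i)$;
- the supports of the $\partial\chi_{\mathcal C,i}$ are nonempty and pairwise disjoint.

For a real vector $\theta=(\theta_{\mathcal C,i})$, let $T_\theta$ be translation by $\sum\theta_{\mathcal C,i}(\partial\chi_{\mathcal C,i},\chi_{\mathcal C,i})$. Let $\mathcal N=\int Q\circ T_\theta\,d\theta$, which is invariant under these translations. Since the supports are disjoint, for $Q(J)>0$ we have
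$$\frac{Q\circ T_\theta}{\mathcal N}=\prod_{\mathcal C,i}p^J_{\mathcal C,i}(\theta_{\mathcal C,i}).$$
Each $p^J_{\mathcal C,i}$ is a continuous, compactly supported, log-concave probability density. It depends on $J$ only through the island of $\mathcal C$.

On triples $(J,u,\theta)$ with $(J,u)\in\mathcal X_{b+s}$, consider the weight
$$Q(J)\ \Psi\big(T_\theta(J,u)\big)\prod_{\mathcal C,i}p^J_{\mathcal C,i}(\theta_{\mathcal C,i}).\tag{5}$$
Its image under $(J,u,\theta)\mapsto T_\theta(J,u)$ has density
$$Q\Psi\,\mathcal N^{-1}\int Q\circ T_{-\theta}\,d\theta=Q\Psi .$$
So (5) has the same total mass as $Q\Psi$ for every $s$. At $s=0$ it couples a new configuration $(J,u)$ to the old one $T_\theta(J,u)$. The two flows agree outside the new islands.

The factor $\Psi\circ T_\theta$ depends on $\theta$ only through the sums $\theta_{\mathcal C}=\sum_i\theta_{\mathcal C,i}\bmod1$, which rotate $u|_{\mathcal C}$. Call $\mathcal C$ **loose** if $\max p^J_{\mathcal C,i}\le\delta$ for all $i$. This property is invariant under every $T_\theta$.

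A unimodal probability density $p$ satisfies $|\sum_{n\in\mathbb Z}p(z+n)-1|\le\max p$. Also, probability densities $P_i$ on the circle satisfy
$$P_1*\dots*P_n-1=(P_1-1)*\dots*(P_n-1).$$
So for a loose cluster, the density $P^J_{\mathcal C}$ of $\theta_{\mathcal C}$ under $\prod_ip^J_{\mathcal C,i}$ obeys $|P^J_{\mathcal C}-1|\le\delta^{n_j}$.

Given $(J,u,\theta)$, declare each loose cluster **erased**, independently, with probability
$$\frac{1-\delta^{n_j}}{P^J_{\mathcal C}(\theta_{\mathcal C})}\in[1-2\delta^{n_j},1].\tag{6}$$
Let $\omega_{j+1}$ record $\omega_j$ and the set of erased clusters, and integrate out $\theta$.

For an erased cluster, the factor (6) makes $\theta_{\mathcal C}$ exactly uniform in this integral. The new weight therefore depends on $u|_{\mathcal C}$ only through the differences $u_p-u_{p'}$, which are determined by $J$ on the island. All other new dependence on $J$ is also confined to the islands.

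Thus the new weight has the required form, with the erased clusters deleted from $A_j$. After normalisation it satisfies (R1). It satisfies (R2) with the same $Y$.

### 3.4. The pins die out

**Lemma 6.** The parameters can be chosen so that, for all $j\le j_*$ and all points $z_1,\dots,z_n$ at mutual distances at least $10\ell_j$,
$$\mathbb P\big(A_j\cap B(z_i,\ell_j)\ne\emptyset\text{ for all }i\big)\le\ell_j^{-4Dn}.$$

*Proof.* For $j=0$ this follows from Lemma 5 once $C\ell_0^D\varepsilon'\le\ell_0^{-4D}$.

Assume the bound at level $j$, and let the $z_i$ be $10\ell_{j+1}$-separated. If $p\in A_j$ and $A_j\cap B(p,2\ell_{j+1})$ has diameter at most $20\ell_j$, then this set is a cluster. So if $A_{j+1}$ meets $B(z_i,\ell_{j+1})$, one of the following events occurs.

1. $B(z_i,3\ell_{j+1})$ contains two points of $A_j$ more than $20\ell_j$ apart.
2. A loose cluster that is not erased meets $B(z_i,\ell_{j+1})$.
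3. A cluster that is not loose meets $B(z_i,\ell_{j+1})$.

Events 2 and 3 occur only when $D=2$. We show that event $\alpha$ occurs at $k$ prescribed indices with probability at most $p_\alpha^k$, where
$$p_1=C\ell_j^{-7D},\qquad p_2=p_3=C\ell_j^{-500}\,\mathbf 1_{D=2}.$$

*Event 1.* Cover each ball by $C\ell_j^{D/2}$ balls of radius $\ell_j$. Two of them, with centres at least $18\ell_j$ apart, meet $A_j$. Apply the induction hypothesis to the $2k$ centres and sum over the choices.

*Event 2.* At most $C$ clusters meet each ball, and no cluster meets two of the balls. Apply (6).

*Event 3.* Work with the level-$j$ configuration. Condition on $\omega_j$ and on the orbit of $(J,u)$ under the $T_\theta$ with *integer* $\theta$. The factor $\Psi$ is constant on this orbit. So, relative to a base point, the integer coordinates are independent, with laws proportional to the restrictions of the $p_{\mathcal C,i}$ to $\mathbb Z$.

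The conditioning determines which clusters are loose. For each prescribed index, select a cluster as in event 3. Select also one of its functions $\chi$, of radius $\varrho$, whose density $p$ has $\max p>\delta$.

Put $N=\lceil64/\delta\rceil$ and let $z_0$ be a mode of $p$. Then $p(z_0\pm N)\le1/N\le p(z_0)/64$. By log-concavity, $p(z+N)\le p(z)/64$ for $z\ge z_0$, and $p(z-N)\le p(z)/64$ for $z\le z_0$. Cauchy–Schwarz now gives
$$\sum_{z\in\mathbb Z}\sqrt{p(z+N)p(z-N)}\le\frac14\sum_{z\in\mathbb Z}p(z).$$
By Markov's inequality, the event
$$\sqrt{Q(J+N\partial\chi)\,Q(J-N\partial\chi)}\le\tfrac12Q(J)\tag{7}$$
has conditional probability at least $1/2$. These events are conditionally independent for the selected clusters.

Call a ball $B(z,3\varrho)$ *rough* if the sum of $Y_e^3$ over its edges exceeds $C_1\varrho^2$. Fix $C_1\geq1$, independently of $R$, so that this threshold is at least twice the mean. All moments of $Y_e$ are bounded uniformly in $R$. The $1000$th centred moment of the sum therefore gives
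$$\mathbb P\big(B(z,3\varrho)\text{ is rough}\big)\le C\varrho^{-1000}.$$

If $B(z_{\mathcal C},3\varrho)$ is not rough, then $f=N\partial\chi$ satisfies $Y_e|f_e|\le2NC_1$ and $\sum Y_e^3f_e^2\le4N^2C_1$. For large $R$, Lemma 4 then rules out (7).

So the probability of event 3 at the $k$ indices is at most $2^k$ times the probability that each of the balls $B(z_i,2\ell_{j+1})$ contains the centre of a rough ball. There are at most $Cn_j\ell_j^3$ choices of centre and radius for each index. Different indices involve disjoint sets of the independent variables $Y_e$. This gives $p_3$.

Finally, sum over the assignments of one event to each index, bounding the minimum of the three estimates by a weighted geometric mean. For large $\ell_0$, the total is at most
$$\big(p_1^{9/10}+p_2^{1/20}+p_3^{1/20}\big)^n\le\ell_j^{-6Dn}=\ell_{j+1}^{-4Dn}.\qquad∎$$

### 3.5. Inserting the sources

We now use the representation at level $j_*$. Write $\Pi=\Pi_{j_*}$ and $d(z)=\operatorname{dist}(z,\{x,y\})$. Let $\square$ be the cube of half-side $6r$ centred at $x$. Let $\mathcal G$ be the event that

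- no plaquette of $A_{j_*}$ touches $\square$, and
- for each $j<j_*$, no point of $A_j$ is within distance $2\ell_{j+1}$ of $\{x,y\}$.

By Lemma 6, $\mathbb P(\mathcal G^c)\le C\sum_j\ell_j^{-3D}\le\eta/4$ for large $\ell_0$.

On $\mathcal G$, the map $\pi_j$ moves only points with $d(z)\ge\ell_{j+1}$. Hence $\Pi$ is the identity near $x$ and $y$, and
$$d(\Pi z)\ge d(z)\prod_j(1-3\ell_j^{-1/4})\ge d(z)/2 .$$

Choose a smooth closed $(D-1)$-form $\Omega$ on the complement of $\{x,y\}$, supported in $B(x,4r)$, with flux $+1$ out of $x$, flux $-1$ out of $y$, and $|\Omega(z)|\le Cd(z)^{1-D}$. To construct it, take the flux form of the Coulomb field of the two charges in $\mathbb R^D$. It is exact outside $B(x,2r)$, so we can cut off a primitive there. The bound is uniform in $r$ by scaling.

On $\mathcal G$ define
$$f_e=\int_{e^*}\Pi^*\Omega,$$
where $e^*$ is the unit face dual to $e$. Stokes' theorem gives $\operatorname{div}f=s$. By (3), $f$ is supported in $\square$ and
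$$|f_e|\le C\phi_e,\qquad\phi_e:=(1+d(e))^{1-D}\,\mathbf 1_{e\subset\square}.$$
By (2) and (4), $f$ vanishes on $F_{j_*}$.

Subtracting from $f$ a lattice path from $x$ to $y$ in $\square$ leaves a real cycle in a cube. This cycle equals $\partial h$ for some $h$ supported in $\square$. Thus $f-\partial h$ is an integer flow, and $h=0$ on $A_{j_*}$.

Translation by $\pm(f,h)$ therefore maps $\mathcal X_b$ to $\mathcal X_{b\pm s}$ and leaves $\Psi$ unchanged. By (R1),
$$\frac{Z(\pm s)}{Z(0)}\ge\mathbb E\Big[\mathbf 1_{\mathcal G}\frac{Q(J\pm f)}{Q(J)}\Big].$$

Let $G=1+\log r$ if $D=2$, and $G=1$ otherwise, so that $\sum_e\phi_e^2\le CG$. By Markov's inequality and the exponential tails of $Y$, with probability at least $1-\eta/4$ we have
$$\sum_eY_e^3\phi_e^2\le C_\eta G\qquad\text{and}\qquad\max_eY_e\phi_e\le C_\eta .$$
For large $R$, Cauchy–Schwarz and Lemma 4 give
$$\frac{\sqrt{Z(s)Z(-s)}}{Z(0)}\ge(1-\eta/2)\exp(-C'_\eta G/R^2).$$
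Increasing $R$ completes the proof of Theorem 3. ∎

## 4. World lines

From now on, constants $C$ depend only on $d$. Up to an additive constant, both Hamiltonians have the form
$$H=-t\sum_{\langle xy\rangle}(a_x^*a_y+a_y^*a_x)+\sum_xV(n_x),\qquad a|n\rangle=c(n)|n-1\rangle .$$

- For the Bose–Hubbard model, $c(n)=\sqrt n$ and $V(n)=\frac U2(n-\rho)^2$. Put $c_*=\sqrt\rho$.
- For the XY model, $a=S^-$, $n=S+S^3$, $c(n)=\sqrt{n(2S+1-n)}$ and $V=0$. Put $\rho=c_*=S$.

In both cases $\gamma(x,y)=\langle a_x^*a_y\rangle$ is real and symmetric. For the XY model and $x\ne y$, it is the correlation in Theorem 2.

Let $\kappa=tc_*^2$ and take $\beta<\infty$. The hypotheses give $\beta\kappa\ge\Gamma$ and $\rho\ge\Gamma$. We will choose $\vartheta\in(0,1/10)$, then $K_0$ large, and then $\Gamma$ large. The symbol $o(1)$ refers to $\Gamma\to\infty$ with $\vartheta$ and $K_0$ fixed, uniformly in everything else.

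Cut $[0,\beta]$ into $M=\lfloor\beta\kappa/K_0\rfloor$ slabs of length $\tau=\beta/M$. Then $K:=\kappa\tau\in[K_0,2K_0]$. A **cell** is a pair $(x,k)$ consisting of a site and a slab.

The Dyson expansion writes $\mathcal Z=\operatorname{Tr}e^{-\beta H}$ as an integral over periodic trajectories $n(s)$, $0\le s\le\beta$, in which particles jump between neighbouring sites. Each jump carries the measure $t\,ds$. Each cell carries the factor
$$\mathcal W_{x,k}=\exp\Big(-\int_{k\tau}^{(k+1)\tau}V(n_x(s))\,ds\Big)\prod_{\text{jumps at }x\text{ in slab }k}c\big(\max\{n_x(s^-),n_x(s^+)\}\big).$$
This factor is set to zero if $n_x$ leaves its allowed range. All weights are nonnegative, so they define a probability measure. In the Bose–Hubbard case, all traces below converge because the particle number is conserved and $V$ grows quadratically.

Let $C_2=C_2(d)$ be a large constant. Set
$$\Delta=C_2\big(\sqrt{\kappa/U}+K\big)\quad\text{(Bose–Hubbard)},\qquad\Delta=\vartheta S\quad\text{(XY)}.$$
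For large $\Gamma$ and all $n$ with $|n-\rho|\le\Delta+K$,
$$\Big|\frac{c(n)}{c_*}-1\Big|\le\vartheta,\qquad\frac{c(n+1)}{c(n)}=1+o(1),\qquad\tau|V(n+1)-V(n)|=o(1).\tag{8}$$
For the XY model this is immediate. For the Bose–Hubbard model it follows from $\sqrt{\kappa/U}\le\rho/\sqrt\Gamma$ and $U/\kappa\le1/\Gamma$.

Call a cell $(x,k)$ **tame** if it contains at most $C_2K$ jumps and $|n_x(s)-\rho|\le\Delta$ throughout the slab.

**Lemma 7.** Fix $\vartheta$ and $\varepsilon_1>0$. If $K_0$ and then $\Gamma$ are large enough, the cells that are not tame form an $\varepsilon_1$-sparse set.

*Proof.* Suppose that we change the hoppings and potentials in slab $k$, obtaining a Hamiltonian $H_k$. The expectation of the factor by which this changes the weight of a trajectory is
$$\frac1{\mathcal Z}\operatorname{Tr}\prod_ke^{-\tau H_k}\le\prod_k\Big(\frac{\operatorname{Tr}e^{-\beta H_k}}{\mathcal Z}\Big)^{1/M},\tag{9}$$
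where the bound is Hölder's inequality for Schatten norms.

*Bose–Hubbard model.* Let $H'$ have hoppings in $[t,2t]$ and potentials $\alpha_xV$ with $\alpha_x\in[\frac12,1]$. We claim that its Gibbs state satisfies
$$v:=\max_x\langle V(n_x)\rangle'\le C\kappa.\tag{10}$$
Let $x$ attain the maximum. Write $H'=H^x+\alpha_xV(n_x)-h_x$, where $h_x$ is the hopping at $x$ and $H^x$ acts on the other sites. Put $z(\alpha)=\sum_{n\ge0}e^{-\beta\alpha V(n)}$. Positivity of the expansion and the Peierls–Bogoliubov inequality give, respectively,
$$z(\alpha_x)\operatorname{Tr}e^{-\beta H^x}\le\operatorname{Tr}e^{-\beta H'}\le e^{-\beta\langle\alpha_xV(n_x)/2-h_x\rangle'}\,z(\alpha_x/2)\operatorname{Tr}e^{-\beta H^x}.$$
Comparison with Gaussian integrals gives $z(1/4)/z(1)\le Ce^{\beta U}$. Using $a_x^*a_y+a_y^*a_x\le n_x+n_y$, we obtain
$$v/4\le8dt\big(\rho+\sqrt{2v/U}\big)+CT+U .$$
Hence $v\le C(t\rho+t^2/U+T+U)\le C\kappa$, which is (10). In particular,
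$$|\langle n_x\rangle'-\rho|\le C\rho/\sqrt\Gamma\qquad\text{for all }x.\tag{11}$$

For $X\subset\Lambda$, define $H_X$ by halving $V$ on $X$ and doubling $t$ on the edges touching $X$. Differentiate the logarithm of the partition function along the segment from $H$ to $H_X$. By (10) and (11),
$$\operatorname{Tr}e^{-\beta H_X}\le\mathcal Ze^{C\beta\kappa|X|}.$$
Let $N_{x,k}$ be the number of jumps in a cell. Each jump belongs to two cells. So for every set $\mathcal S$ of cells, (9) gives
$$\mathbb E\prod_{(x,k)\in\mathcal S}2^{N_{x,k}/2}\exp\Big(\frac12\int_{k\tau}^{(k+1)\tau}V(n_x(s))\,ds\Big)\le e^{CK|\mathcal S|}.$$
Thus, for a suitable $C'$, the cells with $N_{x,k}+\int V>C'K$ are $e^{-K}$-sparse. In any other cell, $V(n_x(s))\le C'\kappa$ at some time, and $n_x$ varies by at most $C'K$. Such a cell is tame if $C_2$ is large.

*XY model.* Doubling $t$ on the edges touching $X$ changes $H$ by at most $C\kappa|X|$ in norm. As above, the cells with more than $C_2K$ jumps are $e^{-K}$-sparse.

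Next put $H_X=H-4t\sum_{x\in X}(S_x^3)^2$ and $\mathcal Z_X=\operatorname{Tr}e^{-\beta H_X}$. There is a basis in which $S^1$, $S^2$ and $(S^3)^2$ are all real. So the reflection inequality [DLS, Lemma 4.1] gives $\mathcal Z_X^2\le\mathcal Z_{X^+}\mathcal Z_{X^-}$ for every reflection between sites. Here $X^\pm$ are the symmetric sets that agree with $X$ on the respective halves of the torus. The resulting chessboard estimate [FILS] is
$$\mathcal Z_X/\mathcal Z\le(\mathcal Z_\Lambda/\mathcal Z)^{|X|/|\Lambda|}.$$

From $2S^i_xS^i_y\le(S^i_x)^2+(S^i_y)^2$ we get $H_\Lambda\ge-4tS(S+1)|\Lambda|$. The coherent-state bound [Li] states that
$$\mathcal Z\ge(2S+1)^{|\Lambda|}\int\exp\Big(2\beta\kappa\sum_{\langle xy\rangle}(\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y)\Big)\prod_xd\sigma_x,$$
where $d\sigma$ is the uniform probability measure on the unit sphere. Restricting each $\sigma_x$ to a cap of radius $(\beta\kappa)^{-1/2}$ around $(1,0,0)$ gives
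$$(\mathcal Z_\Lambda/\mathcal Z)^{1/|\Lambda|}\le C\beta\kappa\,e^{4\beta\kappa/S}.$$
The right side raised to the power $1/M=K/(\beta\kappa)$ is $1+o(1)$. So (9) yields
$$\mathbb E\prod_{(x,k)\in\mathcal S}\exp\Big(4t\int_{k\tau}^{(k+1)\tau}(n_x(s)-S)^2ds\Big)\le2^{|\mathcal S|}.$$
Hence the cells in which $|n_x-S|>\vartheta S/2$ throughout are $2e^{-\vartheta^2K}$-sparse. Any other cell with at most $C_2K$ jumps is tame once $S$ is large. ∎

For a positively oriented spatial edge $e$ in a given slab, let $m_e$ be the number of forward jumps along $e$. Call $e$ **thin** if both its cells are tame and $m_e<\sqrt K$.

**Lemma 8.** For large $K_0$ and $\Gamma$, the thin edges form a $(CK^{-1/2})^{1/(4d)}$-sparse set.

*Proof.* Any set of $n$ such edges contains at least $n/(4d)$ edges with pairwise disjoint cells. Take a trajectory in which these edges are thin. On each of them, insert one forward and one backward jump at arbitrary times in its slab.

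The occupation numbers change by at most one, and only in the two cells of that edge. By (8), each of the two cell factors is multiplied by at least $(1-o(1))(1-\vartheta)^2c_*^2\ge c_*^2/2$. Integrating over the two new times therefore multiplies the weight by at least $K^2/4$ per edge.

Each resulting trajectory arises in at most $(\sqrt K+1)(C_2K+1)$ ways per edge, and the total weight of all trajectories is $\mathcal Z$. So the probability is at most $CK^{-1/2}$ per selected edge. ∎

## 5. Proof of Theorems 1 and 2

Let $R$ and $\varepsilon$ be given by Theorem 3, with $\vartheta$ in place of $\eta$. The dimension will be $D=d$ or $D=d+1$.

**The flow model.** The cells are the vertices of $\Lambda\times\mathbb Z/M\mathbb Z$. A spatial edge carries its number $m_e$ of forward jumps. The vertical edge from $(x,k-1)$ to $(x,k)$ carries $n_x(k\tau)$.

The variable $\xi$ has two parts:

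- the backward jumps, each with measure $t\,ds$;
- for each spatial edge, an infinite i.i.d. sequence of uniform times in its slab.

The forward jumps on $e$ occur at the first $m_e$ times of its sequence. For $v=(x,k)$ put
$$w_v(\xi,m)=\mathcal W_{x,k}\prod_{e\text{ spatial, leaving }v}\frac{(t\tau)^{m_e}}{m_e!},$$
and put $w_v=0$ if some edge at $v$ carries a negative value. In $\mathcal W_{x,k}$, the function $n_x(s)$ is computed from the incoming vertical edge and the jumps in the cell. So $w_v$ is defined for every $m$.

Let $b_0(\xi)_v$ be the number of backward jumps into the cell minus the number out of it. The constraint $\operatorname{div}m=b_0$ is exactly particle conservation. This flow model therefore reproduces the world-line measure.

**Flatness.** Suppose that $v=(x,k)$ is tame and that all its spatial edges have $m_e\ge\sqrt K$. Change each $m_e$ at $v$ by at most $4R$. For large $K_0$, the function $n_x(s)$ changes by at most $4R(2d+1)\le K/2$. By (8):

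- the integral of $V$ changes by $o(1)$;
- each of the at most $C_2K$ retained jumps has its factor multiplied by $1+o(1)$;
- each added or removed jump has factor $(1+o(1))\,c(n_x(k\tau))$, with $n_x(k\tau)$ taken at its original value.

So $\log\mathcal W_{x,k}$ is affine up to $o(1)$. On the same range, $\log m_e!$ is affine up to $CR^2/\sqrt K$. Hence $v$ is $(R,\varepsilon)$-flat when $K_0$ and then $\Gamma$ are large.

A vertex that is not flat is therefore a non-tame cell, a neighbour of one, or an endpoint of a thin edge. By Lemmas 7 and 8, we can make the set of all such vertices $\varepsilon_2$-sparse, with $\varepsilon_2\le\min\{\varepsilon,\vartheta\}/2$.

**The two-point function.** Fix $x\ne y$, and put $\hat x=(x,M-1)$ and $\hat y=(y,M-1)$. The source $\delta_{\hat x}-\delta_{\hat y}$ changes the periodicity condition to $n(0)=n(\beta)+\delta_x-\delta_y$. Thus $\mathcal Z\gamma(x,y)$ is the partition function with this source and with the extra factor $c(n_x(0))\,c(n_y(0)+1)$.

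To control this factor, multiply $w_{\hat x}$ by the indicator of $|n_x(0)-\rho|\le\Delta+K/2$, and do the same at $\hat y$. Write $Z(\cdot)$ for the modified model. At a tame cell, the indicator stays equal to one under changes of size $4R$. So the flatness argument is unaffected, and
$$Z(0)\ge(1-2\varepsilon_2)\mathcal Z\ge(1-\vartheta)\mathcal Z .$$
The modified law is the original law conditioned on an event of probability at least $1/2$. Its non-flat vertices are therefore $\varepsilon$-sparse.

By (8) and the symmetry of $\gamma$, with $s=\delta_{\hat x}-\delta_{\hat y}$,
$$\gamma(x,y)\ge(1-\vartheta)^3c_*^2\,\frac{\sqrt{Z(s)Z(-s)}}{Z(0)}.\tag{12}$$

**Positive temperature, $d\ge2$.** Keep only the spatial edges of the last slab as flow variables. Absorb all other variables into $\xi$, the other cells' weights and constraints into $\nu$, and the vertical currents into $b_0$. This is a flow model on $\Lambda$ with the same $Z(0)$ and $Z(\pm s)$, and flat vertices remain flat.

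For $1\le|x-y|\le L/20$, Theorem 3 with $D=d$ and (12) give
$$\gamma(x,y)\ge(1-\vartheta)^4c_*^2\cdot\begin{cases}|x-y|^{-\vartheta},&D=2,\\ 1,&D\ge3.\end{cases}\tag{13}$$
The bound persists as $\beta\to\infty$.

**Ground states, $d=1,2$.** For large $\beta$ we have $M\ge L$. Apply Theorem 3 on the whole space-time torus. This gives (13) with $D=d+1$. Now let $\beta\to\infty$.

Taking $\vartheta$ small proves Theorem 1(a) and Theorem 2. The density estimate in Theorem 1 is (11).

It remains to remove the restriction $|x-y|\le L/20$ in Theorem 1(b). The quantity
$$\big\langle(a_x-a_y)^*(a_x-a_y)\big\rangle^{1/2}=\sqrt{2\langle n_x\rangle-2\gamma(x,y)}$$
satisfies the triangle inequality. By (11) and (13), it is at most $C\sqrt{\vartheta\rho}$ when $|x-y|\le L/20$ and $\Gamma$ is large. Any two sites are joined by at most $C$ such steps. Hence $\gamma(x,y)\ge(1-C\vartheta)\rho$ for all $x,y$, and taking $\vartheta$ small completes the proof. ∎
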